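\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\ddb}{i\partial\bar\partial}
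\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[A negatively curved surface not covered by a bounded domain]{A negatively curved compact K\"ahler surface not covered by a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We construct a compact K\"ahler surface with negative sectional curvature which is not covered by any bounded domain in $\Cb^2$. Hence the uniformization conjecture for negatively curved K\"ahler manifolds fails even for compact manifolds.
\end{abstract}

\maketitle

\section{Introduction}

A bounded domain $\Omega\subset\Cb^d$ \emph{covers} a compact complex manifold $M$ if there is a holomorphic covering map $\Omega\to M$. A basic problem is to decide which domains and which manifolds occur in this way.

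For the domain there are strong restrictions. It must be biholomorphic to the ball if its boundary is $\Cc^2$, by Wong~\cite{W1977} and Rosay~\cite{R1979}, or only $\Cc^{1,1}$, by Zimmer~\cite{Z2019}. For the manifold, negative curvature has long been expected to be a sufficient condition, as it is when $d=1$.

\begin{conjecture}\label{conj} The universal cover of a compact K\"ahler manifold with negative sectional curvature is biholomorphic to a bounded domain.
\end{conjecture}

This is the compact case of a question of Wu~\cite[p.~195]{W1967} and of a conjecture recorded by Mostow and Siu~\cite[p.~322]{MS1980}; see also~\cite{S2006,GH2025}. We show that it is false.

\begin{theorem}\label{thm:main} There is a compact K\"ahler surface $M$ with negative sectional curvature such that every bounded holomorphic map from the universal cover of $M$ to $\Cb^2$ has a critical point. In particular, no bounded domain covers $M$.
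\end{theorem}

Wu's original hypotheses were weaker than negative sectional curvature. Taking products with curves answers the compact case of his question in every dimension.

\begin{corollary}\label{cor:main} For every $d\ge2$ there is a compact K\"ahler manifold of dimension $d$, with nonpositive sectional curvature and negative holomorphic sectional curvature, which is not covered by a bounded domain.
\end{corollary}

Compact negatively curved K\"ahler manifolds not covered by the \emph{ball} were found by Mostow--Siu~\cite{MS1980}, Zheng~\cite{Zh1996}, Deraux~\cite{D2005} and Stover--Toledo~\cite{ST2022}. Guenancia and Hamenst\"adt~\cite{GH2025} found K\"ahler--Einstein examples, and suggested that uniformization by bounded domains might fail. Without a compact quotient, this failure was established recently.

\begin{theorem}[OpenAI~\cite{O2026}]\label{thm:noncompact} There is a contractible complete K\"ahler threefold with pinched negative sectional curvature which has no bounded holomorphic map to $\Cb^3$ with nowhere vanishing Jacobian.
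\end{theorem}

The example in Theorem~\ref{thm:noncompact} is a Hartogs domain over the ball, whose radius function is built by an infinite induction on scales. We take from~\cite{O2026} the idea of obstructing the logarithm of the Jacobian. Our obstruction has a different source, namely a cycle of compact curves, and most of the work lies in placing such a cycle inside a compact negatively curved surface.

\begin{remark} Treger~\cite{T2015} announced Conjecture~\ref{conj} for residually finite fundamental groups. We do not know whether $\pi_1(M)$ is residually finite in our examples.
\end{remark}

\subsection{A question} Our method gives strictly negative curvature only in dimension two. It also leaves the following weaker form of Conjecture~\ref{conj} undecided.

\begin{question} Does the universal cover of every compact K\"ahler manifold with negative sectional curvature carry a nonconstant bounded holomorphic function?
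\end{question}

\subsection{Outline of the proof of Theorem~\ref{thm:main}} Fix a complex geodesic $Z$ in the ball. Through each point of a cocompact discrete subset of $Z$ draw two more geodesics, $z=\pm cw$ in coordinates centered at that point. The slope $c$ takes two values $c_1$ and $c_2$. We blow up these points, take a cyclic branched cover in the manner of Hirzebruch~\cite{H1983}, and divide by an involution.

\medskip

\emph{Step 1:} The preimage of $Z$ is a nodal curve, and the branching order differs between its sheets. Going around a suitable cycle in this curve changes the natural norm on the canonical bundle by the factor $(c_1/c_2)^{1/3}$. When this factor is large, Harnack's inequality rules out a bounded nowhere vanishing holomorphic two-form (Section~\ref{sec:model}).

\medskip

\emph{Step 2:} For all values of the slopes, the surface has a negatively curved K\"ahler metric which is standard far from $Z$ (Section~\ref{sec:metric}). We first build the metric on a thin convex neighborhood of the branch curves. We then extend it across a family of strongly pseudoconvex hypersurfaces, using a general result proved in Section~\ref{sec:extension}.

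\medskip

\emph{Step 3:} We realize this picture in an arithmetic ball quotient, with an arbitrarily large collar around $Z$ and with the spacing of the points on $Z$ fixed (Section~\ref{sec:arith}). The required finite covers come from a theorem of Stover and Toledo.

\section{Preliminaries}

\subsection{Notation} Let $\Bb\subset\Cb^2$ be the unit ball, and let $\omega_\Bb=-\ddb\log(1-\abs{x}^2)$. The distance is normalized by $\tanh\dist(0,x)=\abs{x}$. A \emph{line} is a complex geodesic in $\Bb$. For a line $C$ put $s_C=\tanh^2\dist(\cdot,C)$. If $C=\{\nu=0\}$ in ball coordinates $(t,\nu)$, then
\[ s_C=\frac{\abs{\nu}^2}{1-\abs{t}^2}. \]
Fix a smooth cutoff $\vartheta:\Rb\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. We write $\rmax$ for a regularized maximum. It is smooth, convex and nondecreasing, it commutes with adding a constant, and it equals $\max$ unless its two arguments are very close.

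\subsection{Curvature} For a K\"ahler metric $g$ on a surface, with local potential $\Phi$, the negative of the curvature tensor is
\begin{equation}\label{eq:curv}
S_{i\bar jk\bar l}=\Phi_{i\bar jk\bar l}-g^{p\bar q}\Phi_{ik\bar q}\Phi_{p\bar j\bar l}.
\end{equation}
We abbreviate
\[ S_0=S_{1\bar11\bar1},\ \ S_1=S_{1\bar11\bar2},\ \ S_2=S_{1\bar12\bar2},\ \ S_2'=S_{1\bar21\bar2},\ \ S_3=S_{1\bar22\bar2},\ \ S_4=S_{2\bar22\bar2}. \]
For a Hermitian matrix $\xi$ with diagonal entries $a,b$ and off-diagonal entry $\zeta$, the quadratic form $\Qc(\xi)=S_{i\bar jk\bar l}\xi^{i\bar j}\xi^{k\bar l}$ is
\[ \Qc=S_0a^2+2S_2(ab+\abs{\zeta}^2)+S_4b^2+\Real\left(2S_2'\zeta^2+4aS_1\zeta+4bS_3\zeta\right). \]
We call the metric \emph{negative} if $\Qc$ is positive definite. This is an open condition on the $4$-jet of $\Phi$. It implies negative sectional curvature, since the curvature of the real plane given by $(1,0)$-vectors $u,v$ is a positive multiple of $-\Qc(i(u\bar v-v\bar u))$. If $S_1=S_2'=S_3=0$, the metric is negative exactly when $S_0,S_2>0$ and $S_0S_4>S_2^2$. For example, $\omega_\Bb$ is negative.

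\begin{observation}\label{obs:curve} Suppose $\Phi(t,n)$ is a K\"ahler potential invariant under $n\mapsto e^{2\pi i/3}n$. Write $\Phi=P(t)+h(t)\abs{n}^2+O(\abs{n}^3)$. The curve $n=0$ is totally geodesic, and on it $S_1=S_2'=S_3=0$ by symmetry. By~\eqref{eq:curv}, $S_0$ and $S_2$ are positive on the curve exactly when
\begin{equation}\label{eq:star}
\log P_{t\bar t}\ \text{ and }\ \log h\ \text{ are strictly subharmonic.}
\end{equation}
Adding $\Lambda(t)\abs{n}^4$ to $\Phi$ adds $4\Lambda$ to $S_4$ on the curve and changes no other component there. So under~\eqref{eq:star} a large $\Lambda$ makes the metric negative near the curve.
\end{observation}

\subsection{Smoothing a branched cover} The next lemma is a version of the smoothing used in~\cite{MS1980,Zh1996}, for an ambient metric of variable curvature. Put
\[ \beta_{r,\delta}(H)=\vartheta(H/r)\left((\delta+H^{1/12})^{12}-\delta^{12}-H\right). \]

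\begin{lemma}\label{lem:smooth} Suppose $\Phi(t,\nu)$ is the potential of a negative metric near $\nu=0$, and depends only on $t$ and $\abs{\nu}$. Let $H=\Phi_{\nu\bar\nu}(t,0)\abs{\nu}^2$. If $r$ is small, and $\delta>0$ is small in terms of $r$, then $\Phi+\beta_{r,\delta}(H)$ is the potential of a negative K\"ahler metric on the cover $\nu=n^{12}$. The bounds on $r$ and $\delta$ are uniform over $\Cc^\infty$-compact families of data.
\end{lemma}

\begin{proof} On $H\ge r/2$ the added term tends to zero in $\Cc^4$ as $\delta\to0$. On $H\le r/2$ the potential is $P(t)+f(H)+E(t,H)$, where $f=(\delta+H^{1/12})^{12}-\delta^{12}$ and $E=O(H^2)$. It is smooth in $(t,n)$.

Consider a point with $\nu\ne0$. Use a normal coordinate for $P$ at its $t$-coordinate, and multiply $\nu$ by a function of $t$, so that $\log H=\log\abs{\nu}^2+b_0\abs{t}^2+O(\abs{t}^3)$ with no pure holomorphic terms in $t$. Let $a_0,b_0,c_0$ be the values of $S_0,S_2,S_4$ for $\Phi$ on $\nu=0$, in a unitary frame. Then $a_0,b_0>0$ and $a_0c_0>b_0^2$.

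Let primes denote derivatives in $\log H$, and put $w=f''$ and $W=w+E''$. The derivatives of $f$ are $O(w)$, those of $E$ are $O(H^2)$, and $H\le w$. Applying~\eqref{eq:curv} in the coordinates $(t,\log\nu)$ and passing to a unitary frame gives
\[ S_0=a_0+O(w),\qquad S_2=b_0\frac{w'}{w}+O(w),\qquad S_4=\frac{(\log W)''}{W}+O(w), \]
while $S_1,S_2',S_3=O(\sqrt w)$.

Now $w$ is a polynomial in $H^{1/12}$ with positive coefficients in degrees $1$ to $12$. Hence $1/12\le w'/w\le1$. Put $\mu=\delta/(\delta+H^{1/12})$. Then $(\log w)''\ge c\mu(1-\mu)$ and $w\le C(1-\mu)(\delta+H^{1/12})^{12}$. Also $E''=c_0H^2+O(H^3)$, and $H/w=1+O(\mu)$ together with its derivatives. Writing $\log W=\log w+\log(1+E''/w)$ we obtain
\[ S_4\ge\frac{c\mu}{(\delta+H^{1/12})^{12}}+c_0-C\mu-Cw\ge c_0-Cw \]
for small $r$ and $\delta$. So $\Qc$ is uniformly positive definite for $n\ne0$, and by continuity also for $n=0$.
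\end{proof}

Apply this to $\omega_\Bb$ and a line $L$, so that $H=s_L$. We obtain negative metrics
\[ \omega_{r,\delta}=\omega_\Bb+\ddb\beta_{r,\delta}(s_L) \]
on the $12$-fold cyclic cover branched along $L$, for $(r,\delta)$ in a connected set $\{r\le r_*,\ 0<\delta\le\delta(r)\}$. We call these pairs \emph{admissible}, and we take $r_*\le1/100$.

The metrics $\omega_{r,\delta}$ are invariant under the stabilizer of $L$. So if $(r,\delta)$ follows a compact path of admissible pairs as $t$ moves out along $L$, and does so slowly enough, then the resulting metric is still negative. We call this \emph{slow variation}.

\subsection{Cones} Let $E$ be a compact curve of genus at least two, $N\to E$ a negative line bundle, and $\Sigma\subset E$ a finite set. Let $H$ be the squared norm of a metric on $N$ such that $\omega_E=\ddb\log H$ has constant curvature.

\begin{lemma}\label{lem:cone} If $A$ is large, then for small $\eta$ the metric $\omega=\ddb(H^A+H^{A+1})$ on $\{0<H<\eta\}$ has the following properties.
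\begin{enumerate}
\item It is negative.
\item For each $\eta'<\eta$ there is a negative K\"ahler metric on $\{H<\eta\}$ which equals $\omega$ on $\{H\ge\eta'\}$, and which off $E$ is $\ddb$ of a function of $H$.
\item Complete $\omega$ by adding a vertex in place of $E$. Near the vertex, the distance to the union of the fibers over $\Sigma$ is a convex function.
\end{enumerate}
\end{lemma}

\begin{proof} We use Calabi's ansatz~\cite{C1979}. For a potential $F(\log H)$ put $\tau=F'$, and regard $\Theta=F''$ as a function of $\tau$. Let $\kappa>0$ be the value of $S_0$ for $\omega_E$. In a unitary frame,~\eqref{eq:curv} gives $S_1=S_2'=S_3=0$ and
\[ S_0=\frac{\kappa}{\tau}+\frac{2\Theta}{\tau^2},\qquad S_2=\Big(\frac{\Theta}{\tau}\Big)',\qquad S_4=\Theta''. \]
With $y=(\kappa+2\Theta/\tau)^{1/2}$ we get $S_2=yy'$ and $S_0S_4-S_2^2=y^3\tau^{-2}(\tau^2y')'$. So the metric is negative exactly when $y$ has positive first and second derivatives as a function of $X=-1/\tau$.

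(1) Here $\Theta/\tau=A+(1+1/A)H+O(H^2)$. So $dy/dX$ is a positive multiple of $H^{A+1}(1+O(H))$, which is increasing for small $H$.

(2) The metric extends smoothly over $E$ if $\Theta(\tau_0)=0$ and $\Theta'(\tau_0)=1$ for some $\tau_0>0$. At $X_0=-1/\tau_0$ this says that $y=\sqrt\kappa$ and $dy/dX=1/(\sqrt\kappa\abs{X_0})$. We must join these data, by a strictly convex function, to the given function $y$ at the point $X_1$ corresponding to $\eta'$. This is possible when the slope of the secant lies strictly between the two end slopes. That holds for $\abs{X_0}$ large, provided $\sqrt{\kappa+2A}>\sqrt\kappa+1/\sqrt\kappa$.

(3) Pull everything back to the universal cover of $E$. The metrics in (2) then live on simply connected tubes with convex boundary, so they are CAT(0). Since $\Theta\ge\tau-\tau_0$, the radius of the modified region tends to zero with $\eta'$, and so does the scale $\tau$ of the base there. Hence the distances converge to those of the lifted cone with a single vertex. This space is therefore CAT(0).

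Let $r$ be the distance to the vertex. Since $dr=d\tau/(2\sqrt\Theta)$ and $\Theta\ge A\tau$, we have $\tau\ge Ar^2$. So the metric dominates $dr^2+Ar^2g_E$. Take $A$ so large that distinct lifts of points of $\Sigma$ are more than $\pi/\sqrt A$ apart. Then a geodesic between two of the corresponding fibers passes through the vertex. Each fiber is convex, being the fixed set of a rotation. So their union is convex, and the distance to it is a convex function~\cite[II.2.5]{BH1999}.
\end{proof}

\section{Extending negative metrics}\label{sec:extension}

Here we show that a negative metric on a strictly convex region extends across any family of strongly pseudoconvex hypersurfaces. Curvature is a pointwise matter, so we state the result for jets.

\begin{proposition}\label{prop:extend} Let $\varphi_0<0$, and let $\Jc$ be a compact set of $4$-jets at $0\in\Cb^2$ of pairs $(\varphi,\Phi)$ of real functions. Assume that for each pair:
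\begin{enumerate}
\item $\varphi(0)\in[\varphi_0,0]$, $d\varphi\ne0$, and $\ddb\varphi$ is positive on $\ker\partial\varphi$;
\item if $\varphi(0)=\varphi_0$, then $\ddb\Phi$ is a negative K\"ahler metric for which $\{\varphi\le\varphi_0\}$ is strictly convex.
\end{enumerate}
Then there are $\lambda>0$ and a smooth function $\chi$ on $(-\infty,0)$ such that $\chi=0$ on $(-\infty,\varphi_0]$, the function $\chi(t)+\lambda\log(-t)$ extends smoothly to $t=0$, and $\ddb(\Phi+\chi\circ\varphi)$ is a negative K\"ahler metric at $0$ for every pair in $\Jc$ with $\varphi(0)<0$.
\end{proposition}

The proof occupies the rest of this section. Replacing $\varphi$ by $e^{C\varphi}-1$, we may assume that $\ddb\varphi>0$. Adding to $\Phi$ a convex increasing function of $\varphi$ which vanishes near $\varphi_0$, we may assume that $\ddb\Phi>0$. After scaling $\varphi$ we may assume that $\ddb\varphi\le\ddb\Phi$.

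\subsection{The curvature} We will have $\chi',\chi'',\chi'''\ge0$. At the given point put
\[ \tau=1+\chi',\qquad v=\chi''/\tau,\qquad v_3=\chi'''/\tau,\qquad v_4=\chi''''/\tau. \]
Freeze $\tau$ and let $G=\tau^{-1}\ddb(\Phi+(\tau-1)\varphi)$. These K\"ahler metrics form a precompact family.

Take $G$-normal coordinates with $\varphi_1=0$, $\varphi_2=1$, $G_{1\bar1}=1$ and $G_{1\bar2}=0$. Put $\gamma=G_{2\bar2}$, $l=\varphi_{1\bar1}$ and $B=\varphi_{11}$. Then $c\le l\le1$. Since $\ddb\varphi-G=O(1/\tau)$, we also have $l=1+O(1/\tau)$ and $\varphi_{1\bar2}=O(1/\tau)$.

The metric $\tau^{-1}\ddb(\Phi+\chi\circ\varphi)$ is diagonal at the point, with entries $1$ and $\gamma+v$. The third derivatives of its potential are
\[ v_3\varphi_i\varphi_k\varphi_{\bar q}+v(\varphi_{i\bar q}\varphi_k+\varphi_{k\bar q}\varphi_i+\varphi_{ik}\varphi_{\bar q}). \]
Differentiating once more and using~\eqref{eq:curv}, we find that its curvature is that of $G$ plus the following terms:
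\begin{equation}\label{eq:table}
\begin{aligned}
S_0&:\ 2vl^2+v\abs{B}^2\gamma/(\gamma+v), \\
S_1&:\ O(v),\\
S_2&:\ v_3l-v^2l^2+O(v),\\
S_2'&:\ v_3B\gamma/(\gamma+v)+O(v),\\
S_3&:\ \varphi_{1\bar2}(2v_3-2v^2l)+v_3\,\frac{\gamma\varphi_{12}-v\varphi_{1\bar2}}{\gamma+v}+O(v),\\
S_4&:\ v_4-v_3^2/(\gamma+v)+O(v_3+v+v^2).
\end{aligned}
\end{equation}
The implied constants depend only on $\Jc$.

Where $\chi''>0$, regard $\Theta=\chi''$ as a function of $\tau$. Define $\kappa$ by $1+\kappa=\tau\Theta'/\Theta$, and let a dot denote $\tau\,d/d\tau$. Then
\[ \dot v=\kappa v,\qquad v_3=(1+\kappa)v^2,\qquad v_4-v_3^2/v=v^3\big(\kappa(1+\kappa)+\dot\kappa\big). \]

\begin{lemma}\label{lem:criteria} There are constants $v_0,M,C_1,\epsilon>0$ such that the metric is negative in each of the following cases.
\begin{enumerate}
\item[(a)] $v\ge v_0$, $\kappa\ge1$, and $\kappa(1+\kappa)+\dot\kappa\ge\frac23(1+\kappa)^2$.
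\item[(b)] $\max\{M/v,M/\tau\}\le\kappa\le3$ and $\dot\kappa\ge-\kappa/4$.
\item[(c)] $v\le v_0$, $\varphi-\varphi_0\le\epsilon$, $\tau\le1+\epsilon$, $v_3\ge C_1v$, and $v_4\ge C_1v_3^2$.
\end{enumerate}
\end{lemma}

\begin{proof} Suppose $v\ge1$ and $\kappa>0$. Divide the second basis vector by $\sqrt v$, and divide the curvature tensor by $v$. Then~\eqref{eq:table} gives
\begin{gather*}
S_0\ge2l^2-C/v,\qquad S_2=l(1+\kappa-l)+O(1/v),\\
S_4\ge\kappa(1+\kappa)+\dot\kappa-C(1+\kappa)/v,\qquad \abs{S_1}\le Cv^{-1/2},\\
\abs{S_2'}\le C(1+\kappa)/v,\qquad \abs{S_3}\le C(1+\kappa)v^{-1/2}(1/\tau+1/v).
\end{gather*}

In case (a), use $a$, $(1+\kappa)b$ and $\sqrt{1+\kappa}\,\zeta$ as variables. Up to an error which tends to zero with $1/v_0$, the form $\Qc$ dominates $2l^2a^2+2l'(ab+\abs{\zeta}^2)+\frac23b^2$ for some $l'\in[l/2,l]$. This is uniformly positive definite.

In case (b), use $a$, $\sqrt\kappa\,b$ and $\sqrt\kappa\,\zeta$. Up to an error $O(M^{-1/2})$, the form $\Qc$ dominates $2a^2+2\sqrt\kappa\,ab+(\frac34+\kappa)b^2+2\abs{\zeta}^2$. This is also uniformly positive definite.

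In case (c), keep the original basis. If $\epsilon$ is small, then $G$ is uniformly negative, and strict convexity gives $l-\abs{B}\ge c$. By~\eqref{eq:table},
\begin{multline*}
\Qc\ge c\abs{\xi}^2+2vl^2a^2+cv_3\abs{\zeta}^2-Cv\abs{\zeta}(\abs{a}+\abs{\zeta})\\
-C(v+v_3)\abs{b}\abs{\xi}+(v_4-Cv_3^2)b^2,
\end{multline*}
where $C$ depends on $v_0$. For large $C_1$, the second and third terms absorb the fourth, and the first and last terms absorb the fifth.
\end{proof}

\subsection{The choice of $\chi$} Choose a smooth function $P>0$ on $(0,\infty)$ such that
\begin{itemize}
\item $P(w)=w\log^2w$ near $0$;
\item $(\log P)'\ge2C_1$ on $(0,2v_0]$;
\item $(\log P)'\ge5/(3w)$ on $[v_0,\infty)$, with equality for large $w$.
\end{itemize}
For a large number $N$, let $w=\chi''$ be the solution of $w'=NP(w)$ which leaves $0$ at $\varphi_0$. Near $\varphi_0$ it equals $\exp(-1/(N(\varphi-\varphi_0)))$, so $\chi$ is smooth.

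When $N$ is large, case (c) applies while $v\le v_0$. After that $\Theta\Theta''\ge\frac23\Theta'^2$ and $1+\kappa=\tau NP(w)/w^2$. The last expression is large for bounded $w$, and equals $3\tau/(\tau-1+O(1/N))$ for large $w$. So case (a) applies.

Follow this solution until $\tau$ reaches a large fixed value $\tau_1\ge M$. At that moment $\varphi-\varphi_0=O(1/N)$, $v\ge cN^3$, $2<\kappa<3$ and $\dot\kappa\ge-\kappa/5$.

From then on we prescribe $\kappa$ as a function of $\sigma=\log\tau$, in three phases.
\begin{enumerate}
\item Let $\dot\kappa=-\kappa/5$ until $\kappa v=2M$. This takes a $\sigma$-interval of length $O(\log N)$, during which $v$ grows by a bounded factor.
\item Keep $\kappa v=2M$ on a $\sigma$-interval of some length $\sigma_2$. Here $\dot\kappa=-\kappa^2$, and $v$ grows linearly.
\item Increase $\kappa$ to $1$, and keep it there.
\end{enumerate}
The product $\kappa\tau$ increases throughout, so case (b) applies. There is room in the inequalities to smooth the corners of $\kappa$.

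The total range of $\varphi$ is $\int d\sigma/v$. For $\sigma_2=0$ it tends to zero as $N\to\infty$. For fixed $N$ it tends continuously to infinity with $\sigma_2$. So we can choose $N$ and $\sigma_2$ to make it equal $\abs{\varphi_0}$. In the last phase $\Theta=\tau^2/\lambda$ for a constant $\lambda$, and therefore $\chi(t)=-\lambda\log(-t)-t+\mathrm{const}$. This proves Proposition~\ref{prop:extend}. \qed

\section{The local models}\label{sec:model}

\begin{definition} A \emph{configuration} consists of a line $Z$, a set $\Pc\subset Z$ of \emph{vertices}, and two lines $L_p^\pm$ through each vertex $p$. In ball coordinates $(z,w)$ centered at $p$ with $Z=\{w=0\}$, we require
\[ L_p^\pm=\{z\pm c_pw=0\},\qquad 0<c_p\le1/2. \]
The \emph{spacing} is the infimum of the distances between vertices, and we require it to be at least $10$. We also fix a discrete group $\Delta$ of automorphisms of $\Bb$ which preserves the configuration and is cocompact on $Z$. Each element of $\Delta$ must preserve all the signs or reverse all of them. The set $\Pc$ may be empty.
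\end{definition}

Let $\rho(z,w)=(z,-w)$. Choose a holomorphic function $f_+$ on $\Bb$ with divisor $\sum L_p^+$, and put $f_-=f_+\circ\rho$. Blow up the vertices, and let $\wt U$ be the normalization of the cover
\begin{equation}\label{eq:cover}
y_1^4=f_+/f_-,\qquad y_2^3=wf_+f_-.
\end{equation}
This cover is unramified along the exceptional curves. It has order $12$ along the lines $L_p^\pm$ and order $3$ along $Z$. The strict transforms of these lines are disjoint, so $\wt U$ is smooth.

The reflection $\rho$ lifts to the involution $\wt\rho(y_1,y_2)=(1/y_1,-y_2)$. The two \emph{models} of the configuration are $U=\wt U$ and $U=\wt U/\wt\rho$. We write $\wt\Delta$ for the group of automorphisms of $U$ induced by lifts of elements of $\Delta$.

Near a vertex $p$, use $(z,c_pw)$ as coordinates and multiply $y_1,y_2$ by units. The equations become
\begin{equation}\label{eq:standard}
y_1^4=(z+w)/(z-w),\qquad y_2^3=w(z^2-w^2).
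\end{equation}
So a neighborhood of the curve $E_p\subset U$ over $p$ is a neighborhood of the zero section in a negative line bundle which does not depend on $c_p$. The curves over $Z$ and $L_p^\pm$ are fibers of this bundle.

Over $Z$ there are four discs in $\wt U$, labeled by $y_1\in\{\pm1,\pm i\}$. The involution $\wt\rho$ fixes the first two pointwise and exchanges the other two. Its only other possible fixed points lie on $E_p$, over the direction $z=0$. But there $y_1^4=-1$, so $y_1\ne1/y_1$. Hence $\wt U/\wt\rho$ is smooth. By the Riemann--Hurwitz formula, $E_p$ has genus $4$ in $\wt U$ and genus $2$ in $\wt U/\wt\rho$.

Each curve in $U$ over a line $\{\nu=0\}$ of the configuration has normal coordinate $\nu^{1/\alpha}$ away from the curves $E_p$. We have $\alpha=12$ for the lines $L_p^\pm$. In $\wt U/\wt\rho$ there are two kinds of discs over $Z$:
\[ \alpha_0=3/2\ \text{ on the fixed discs},\qquad \alpha_1=3\ \text{ on the remaining disc}. \]
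The automorphism $y_2\mapsto e^{2\pi i/3}y_2$ fixes all of these curves pointwise.

\begin{proposition}\label{prop:obstruction} Fix $Z$ and a partition $\Pc=\Pc_1\sqcup\Pc_2$ such that each $\Pc_i$ is at bounded distance from every point of $Z$. There is a constant $C_0$ with the following property.

Suppose that $c_p=c_i$ for $p\in\Pc_i$, and that $c_1/c_2>C_0$. Let $Y_0$ be the full preimage of $Z$ in $U=\wt U/\wt\rho$. Suppose a neighborhood of $Y_0$ has a locally biholomorphic map to a compact surface $M$, invariant under a subgroup of $\wt\Delta$ which is cocompact on $Y_0$. Then the universal cover of $M$ has no nowhere vanishing holomorphic two-form which is bounded in a metric lifted from $M$.
\end{proposition}

\begin{proof} Suppose $\Omega$ is such a form, and pull it back to the universal cover of the neighborhood of $Y_0$. The components of the lift of $Y_0$ are discs of four types. They lie over a disc with exponent $\alpha_j$, for $j=0,1$, or over a curve $E_p$ with $p\in\Pc_i$, for $i=1,2$. We put a norm on the canonical bundle along each component. Below, $\asymp$ denotes comparison with constants independent of $c_1$ and $c_2$.

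On a disc with exponent $\alpha_j$, write $\Omega=J\,dz\wedge d(w^{1/\alpha_j})$. The quantity $\abs{J}(1-\abs{z}^2)^{1+1/(2\alpha_j)}$ does not depend on the ball coordinates. Define $\norm{\Omega}_Z$ by multiplying it by $\abs{z}^{\vartheta(2\abs{z})/\alpha_j}$ near each vertex, with $z$ centered at that vertex. Along $E_p$, define $\norm{\Omega}_E$ using a fixed smooth norm in the model~\eqref{eq:standard}.

At a node, the coordinates of that model are $z$ and $(c_iw/z)^{1/\alpha_j}$, and
\[ \Omega=J\,(z/c_i)^{1/\alpha_j}\,dz\wedge d\big((c_iw/z)^{1/\alpha_j}\big). \]
So $\norm{\cdot}_Z$ is smooth and nondegenerate at the node, and there
\begin{equation}\label{eq:node}
\norm{\Omega}_E\asymp c_i^{-1/\alpha_j}\norm{\Omega}_Z.
\end{equation}

Let $m_j^Z$ and $m_i^E$ be the suprema of these norms over all components of the corresponding type. They are positive, and they are finite by cocompactness. On a component whose type has supremum $m$, the function $u=\log(m/\norm{\Omega})$ is smooth and nonnegative. Since $\Omega$ has no zeros, the hyperbolic Laplacian of $u$ is the curvature of the norm. This is bounded independently of $c_1$ and $c_2$.

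Choose a point where $u\le1$. On its component, there is a node with each of the two adjacent types within a bounded distance. By Harnack's inequality, $u\le C$ at those nodes. So each supremum is comparable to the supremum over the nodes of either adjacent type. Then~\eqref{eq:node} gives
\[ m_i^E\asymp c_i^{-1/\alpha_j}m_j^Z\qquad\text{for all }i,j. \]
Eliminating the four suprema, we get $(c_1/c_2)^{1/\alpha_0-1/\alpha_1}=(c_1/c_2)^{1/3}\asymp1$. This is false when $c_1/c_2$ is large.
\end{proof}

\section{Negative metrics on the local models}\label{sec:metric}

\begin{proposition}\label{prop:metric} There is an absolute constant $D_0$ with the following property. Let $U$ be a model of a configuration with spacing at least $D_0$, and let $(r,\delta)$ be admissible. Then there are $R>0$ and a $\wt\Delta$-invariant negative K\"ahler metric on $U$ which, at distance greater than $R$ from $Z$, equals
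\[ \omega_\Bb+\sum_{p,\pm}\ddb\beta_{r,\delta}(s_{L_p^\pm}). \]
\end{proposition}

The essential point is that $D_0$ does not depend on the slopes $c_p$, although $R$ does.

In the proof all choices are made equivariantly. Let $Y\subset U$ be the preimage of the union of all the lines. For $L=L_p^\pm$, take coordinates $(t,\nu)$ centered at $p$ with $L=\{\nu=0\}$, and put $T=1-\abs{t}^2$. The \emph{end} of $L$ is the part of $\Bb$ where $T$ is small. It is a small neighborhood of the circle $\partial L$. A function on an end is \emph{homogeneous} if it depends only on $s_L$. Away from the ends, $\wt\Delta$ acts cocompactly on the part of $U$ over $\overline\Bb\setminus\partial Z$, with the sphere included.

\subsection{A metric near $Y$} Choose an integer $A$ as in Lemma~\ref{lem:cone} for the two line bundles arising from~\eqref{eq:standard}. Here $\Sigma$ is the set where the other components of $Y$ meet $E_p$. Put $k=12(A+3)$.

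Let $C$ be a line of the configuration and $t$ the orthogonal projection to $C$. For a vertex $p\in C$, let $t_p$ be a coordinate on $C$ centered at $p$, and put $\vartheta_p=\vartheta(3\dist(p,t)/D_0)$. Define
\[ P=-\log(1-\abs{t}^2)+\sum_p\vartheta_p\log\frac{k(1-\abs{t_p}^2)}{1-\abs{t_p}^{2k}},\qquad G=\sum_p\vartheta_p\log\abs{t_p}^2. \]
The logarithms in the two sums tend to zero at infinity, with all their hyperbolic derivatives. Near $p$, the form $\ddb P$ is the pullback of the Poincar\'e metric by $t_p^k$. So we can fix $D_0$, depending only on $k$, such that the potential
\[ \Phi=P+(e^{kG}s_C)^{1/\alpha} \]
satisfies~\eqref{eq:star} along each curve over $C$, away from the curves $E_p$. We now modify $\Phi$ in three ways.

\emph{Near $E_p$.} Let $H$ be the squared norm in Lemma~\ref{lem:cone}. Near the fiber in question choose line bundle coordinates $(\hat t,\hat n)$ such that $\hat t=t_p$ on the fiber and $H=\mathrm{const}\cdot|\hat t|^2(1-|\hat n|^2)^{-b}$ for some $b>0$. In the coordinate $t_p$, replace $\Phi$ by
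\[ \log k+\big(1-\vartheta(|\hat t|/t_1)\big)(\Phi-\log k)+\sigma\,\vartheta(|\hat t|/t_0)\,(H^A+H^{A+1}). \]
We choose first $t_0$, then $\sigma$, then $t_1$ small.

Condition~\eqref{eq:star} persists for the following reasons. In the outer cutoff region the change is small. Between the two cutoff regions we are adding functions with strictly subharmonic logarithms, and this property passes to sums. In the inner cutoff region, the contributions of $H^A+H^{A+1}$ to $P_{t\bar t}$ and $h$ have logarithms whose Laplacians are bounded below by a positive constant. By the choice of $k$, the contributions of $\Phi-\log k$ are smaller by a factor $O(|\hat t|^6)$.

Near $E_p$ the new potential is $\log k+\sigma(H^A+H^{A+1})$ on every fiber. We use this formula on a full punctured neighborhood of $E_p$.

\emph{On the ends.} There $\Phi=-\log T+s_L^{1/12}$. The potential of $\omega_{r,\delta}$ is $-\log T+12\delta^{11}s_L^{1/12}+O(s_L^{1/6})$. Interpolate slowly from the first to the second. This preserves~\eqref{eq:star}.

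\emph{In between.} Add $\Lambda(t)s_C^{2/\alpha}$, where $\Lambda\ge0$ vanishes near the curves $E_p$ and far out on the ends, and is large on the remaining part.

By Observation~\ref{obs:curve} and Lemma~\ref{lem:cone}, we obtain a negative metric $\omega_0$ on a neighborhood of $Y$, with each $E_p$ collapsed to a cone point. The other components of $Y$ are totally geodesic, and $\omega_0=\omega_{r,\delta}$ on the ends. Off $Y$ we have $\omega_0=\omega_\Bb+\ddb\Phi_0$ for an invariant function $\Phi_0$.

\subsection{A convex neighborhood and an exhaustion} Let $u$ be the $\omega_0$-distance to $Y$. For small $r_1$, this function is convex on $\{u\le r_1\}$. Near the cone points this is Lemma~\ref{lem:cone}(3), and elsewhere $u$ is the distance to a totally geodesic curve. It is homogeneous on the ends.

In fact $u$ is $\Cc^1$ and $u^2$ is strictly convex where $u>0$. Indeed, near such a point $u$ is a constant plus the distance to a convex sublevel set, and the curvature between the point and that set is strictly negative. So the Hessian comparison theorem applies.

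\begin{lemma}\label{lem:phi1} There is a $\Delta$-invariant negative function $\varphi_1$ on the complement of the lines in $\Bb$ with these properties.
\begin{enumerate}
\item It tends to $-\infty$ at the lines, and equals $\log s_L$ on the end of each $L$.
\item Away from the boundaries of the lines it extends smoothly to the sphere, where it vanishes.
\item It has no critical points and has strongly pseudoconvex level sets, the sphere included.
\item It increases under dilations centered at $p$, near each vertex $p$.
\end{enumerate}
\end{lemma}

\begin{proof} In coordinates centered at $p$, the closures of $L_p^\pm$ lie in $\{\abs{z}<1/2\}$. Let $\theta_p(z)$ be a cutoff equal to $1$ for $\abs{z}\le0.6$ and to $0$ for $\abs{z}\ge0.7$. Put
\[ \varphi_1=N(\log s_Z+s_Z-1)+\sum_p\theta_p\big(\log s_{L_p^+}+\log s_{L_p^-}\big). \]
Each $\log s_C$ is plurisubharmonic and vanishes on the sphere. If $C$ passes through $p$, its derivative along the dilation field at $p$ is at least $2$. The Levi form of $\log s_Z+s_Z$ is uniformly positive on $\{\abs{z}\le0.7\}$, and the terms involving derivatives of $\theta_p$ are bounded. Outside the supports of the $\theta_p$, the function depends only on $s_Z$. So (2), (3) and (4) hold for large $N$.

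On the end of $L$ we have $\varphi_1=\log s_L+\psi$, where $\psi$ is smooth on the closed ball there and vanishes on the sphere. Replace $\psi$ by $(1-\vartheta(T/T_0))\psi$. Use ball coordinates centered at a point of $L$ with $T\asymp T_0$. In them the new remainder is $O(T_0)$ in $\Cc^2$, and still vanishes on the sphere. The level sets of $\log s_L$ are uniformly strongly pseudoconvex in the coordinates $(t,\log\nu)$. So (3) persists for small $T_0$.
\end{proof}

After decreasing $r_1$, there is a vector field on $\{0<u\le r_1\}$ along which both $u$ and $\varphi_1$ strictly increase. To construct it, patch the dilation fields near the cone points with the normal radial fields along the curves. The dilation orbits are geodesics from the cone point, so $u$ increases along them by convexity.

Choose $r_0$ so small that
\[ \sup_{u\le2r_0}\varphi_1<\inf_{u=r_1}\varphi_1-2. \]
On $\{r_0/2\le u\le r_1\}$, replace $u^2$ by a smooth strictly convex $\Cc^1$-approximation~\cite{GW1979}, leaving it unchanged on the ends. Put $W=\{u\le r_0\}$. Fill in the curves $E_p$ deep inside $W$ using Lemma~\ref{lem:cone}(2). Now $\omega_0$ is a smooth negative metric near $W$, and $W$ is strictly convex.

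Choose $C$ so that $e^{C\varphi_1}$ is strictly plurisubharmonic on $\{r_0/2\le u\le r_1\}$. Define $\varphi$ there by
\[ e^{C\varphi}=\rmax\big(e^{C\varphi_1},\,a+a'u^2\big), \]
and put $\varphi=\varphi_1$ further out. We choose $a$ and a small $a'>0$ so that the second argument dominates near $\partial W$ and the first dominates near $\{u=r_1\}$.

Outside $W$, the function $\varphi$ has no critical points and has strongly pseudoconvex level sets. It takes its least value $\varphi_0$ exactly on $\partial W$. It is homogeneous on the ends, where $W=\{s_L\le s_0\}$.

Finally, far out on each end, use slow variation to make $r<s_0/2$. Tubes around $L$ are strictly convex for every $\omega_{r,\delta}$, so $W$ stays strictly convex. Beyond this stretch, $\omega_0=\omega_\Bb$ near $\partial W$.

\subsection{Closing off the ends} On the end of $L$ write $\varphi=F(d_1)$, where $d_1=-\log(1-s_L)$. For a very small $T_1$, to be chosen last, replace $\varphi$ by $F(d)$, where
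\[ d=\rmax(d_1,d_2),\qquad d_2=-\log(1-\abs{x}^2)+\log T_1. \]
This changes $\varphi$ only where $T\le CT_1$. It cuts $W$ off by a large ball centered at $p$, and $\varphi$ is now a smooth defining function for the sphere near $\partial L$.

Both $d_1$ and $d_2$ are convex for $\omega_\Bb$. The function $d_1$ is strictly convex off $L$, and the level sets of $d_2$ are uniformly strictly convex. Taking the regularization in $\rmax$ small compared with $s_0$, we see that the new level sets are strictly convex, uniformly in $T_1$.

On this part of the end we work in $\Bb$, with the metric $\omega_\Bb$ in place of $\omega_0$, and postpone the smoothing along $L$. Elsewhere, cut off $\Phi_0$ outside a neighborhood of $W$. Define
\[ \omega=\omega_\Bb+\ddb\Phi_0+\ddb\big(\theta(\varphi)\log(-\varphi)\big), \]
where $\theta$ is $0$ near $\varphi_0$ and $1$ near $0$. The last term cancels the singularity of $\omega_\Bb$, so $\omega$ is smooth up to the sphere.

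The jets of $\varphi$ and of local potentials of $\omega$, at the points with $\varphi_0\le\varphi\le0$, lie in a compact set $\Jc$ which is independent of $T_1$. There are three regions to consider.
\begin{itemize}
\item The first is a fixed region, compact modulo $\wt\Delta$.
\item The second is the part of an end where the data are homogeneous.
\item The third is $\{T\le CT_1\}$. Here we use ball coordinates centered at points of $L$ with $T=T_1$. In these coordinates $d_2$ converges smoothly to a Busemann function as $T_1\to0$.
\end{itemize}
The closure of this set of jets satisfies the hypotheses of Proposition~\ref{prop:extend}. We obtain $\chi$ and $\lambda$, independent of $T_1$, such that $\omega_1=\omega+\ddb\chi(\varphi)$ is negative. It equals $\omega$ on $W$.

It remains to smooth $\omega_1$ along the outer part of each $L$. There $\omega_1$ is invariant under rotation about $L$, and it is asymptotic to $\lambda\omega_\Bb$. Its germs along $L$ form a precompact family of negative metrics with negative limits, independent of $T_1$. So Lemma~\ref{lem:smooth} gives an admissible pair $(r_2,\delta_2)$ which works for all of them. We may assume that $r_2<s_0/2$ and that $(r_2/\lambda,\delta_2/\lambda^{1/12})$ is also admissible.

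Use slow variation inside $W$ to pass to the parameters $(r_2,\delta_2)$. This takes a finite stretch of $L$, and we now choose $T_1$ so that $W$ is cut off beyond that stretch. From there on, add $\ddb\beta_{r_2,\delta_2}(H)$ to $\omega_1$, with $H$ as in Lemma~\ref{lem:smooth}. The two definitions agree where they overlap, since $H=s_L$ inside $W$. We now have a smooth negative metric on all of $U$.

\subsection{Returning to the ball metric} Off $Z$ we have $\omega_\Bb=\ddb\log(s_Z/(1-s_Z))$. So near the sphere $\omega_1=\lambda\omega_\Bb+\ddb\psi$, where
\[ \psi=(1-\lambda)\log\frac{-\varphi\, s_Z}{1-s_Z}+\text{a smooth function of }\varphi. \]
The function $\psi$ is invariant and smooth up to the sphere. So it is bounded, and its hyperbolic derivatives tend to zero as $\varphi\to0$. Likewise $H/(\lambda s_L)\to1$, with all derivatives.

Multiply $\psi$ and $\log(H/(\lambda s_L))$ by $\vartheta(-\log(-\varphi)/R')$, for a large $R'$. Where this cutoff varies, the metric is arbitrarily close, in local charts on $U$, to $\lambda\omega_\Bb$ or to $\lambda\omega_{r_2/\lambda,\delta_2/\lambda^{1/12}}$. So it remains negative. Divide by $\lambda$, and use slow variation once more to reach the prescribed pair $(r,\delta)$. This proves Proposition~\ref{prop:metric}. \qed

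\section{The compact surfaces}\label{sec:arith}

Let $\Oc=\Zb[e^{\pi i/4}]$, which is a principal ideal domain, and put
\[ \ip{x,y}=-\sqrt2\,x_0\bar y_0+x_1\bar y_1+x_2\bar y_2. \]
The negative lines for this form make up $\Bb$, and a positive vector $x$ defines a line $x^\perp\subset\Bb$. The group $G$ of $\Oc$-linear isometries is a cocompact arithmetic lattice of simple type.

Let $\dagger$ be a Galois automorphism with $\sqrt2^{\,\dagger}=-\sqrt2$. The conjugate form is positive definite. We use two elementary facts repeatedly.
\begin{itemize}
\item A nonzero $a\in n\Oc$ satisfies $\abs{a}|a^\dagger|\ge n^2$.
\item If $x^\perp$ and $y^\perp$ are within distance $R$, then $\abs{\ip{x,y}}^2\le\cosh^2(R)\ip{x,x}\ip{y,y}$.
\end{itemize}
Write $x=(x',x_2)$, and let $e_0,e_1,e_2$ be the standard basis. Let $\rho$ be the reflection $(x',x_2)\mapsto(x',-x_2)$.

\subsection{The arrangement} Fix a large even integer $m_0$. Suppose $u\ne v$ are unit vectors in $\Oc^3$, both congruent to $e_1$ modulo $m_0$. Then $\ip{u,v}\ne1$ by definiteness of the conjugate form, so $\abs{\ip{u,v}-1}\ge m_0^2/2$. We take $m_0$ large enough that $u^\perp$ and $v^\perp$ are always at distance at least $D_0+10$.

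Choose two such vectors $u_1,u_2$ in $\Oc^2\times0$. Choose a multiple $m$ of $2m_0$ with $\ip{u_1,u_2}\not\equiv1\pmod{m/2}$. These data are fixed from now on.

For an integer $K\ge3$, choose a unit $\upsilon>0$ of $\Zb[\sqrt2]$ with $1\le K\upsilon\le3$. Put
\[ c_1=\frac1{2K\upsilon},\qquad c_2=\frac1{2K}. \]
Then $c_i\le1/2$, $|c_i^\dagger|\le1/2$, and $c_1/c_2\ge K/3$.

Finally, let $\ell\equiv7\pmod8$ be a prime not dividing $Km$, and put $q=Km\ell$. Define
\begin{align*}
\Lc_i^\pm&=\big\{x\in(u_i+m\Oc^2)\times(\pm c_i+q\Oc):\ip{x,x}=1+c_i^2\big\},\\
\Zc&=\big\{e\in q\Oc^2\times(1+Kq\Oc):\ip{e,e}=1\big\}.
\end{align*}
Put $\Lc^\pm=\Lc_1^\pm\cup\Lc_2^\pm$ and $\Lc=\Lc^+\cup\Lc^-$. For $x\in\Lc_i^\pm$ write $c_x=\pm c_i$.

Let $\Gamma\le G$ be the principal congruence subgroup of level $4Kq$. It preserves $\Lc^\pm$ and $\Zc$. The reflection $\rho$ normalizes $\Gamma$, exchanges $\Lc^+$ and $\Lc^-$, and preserves $\Zc$ up to sign.

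\begin{lemma}\label{lem:pairs} If $x\ne y$ in $\Lc$ define lines within distance $1$, then $c_y=-c_x$, the vector $e=(x-y)/(2c_x)$ lies in $\Zc$, and $\ip{x,e}=c_x$.
\end{lemma}

\begin{proof} Let $x\in\Lc_i^{\pm}$ and $y\in\Lc_j^{\pm}$, with independent signs. Put $t=\ip{x,y}-c_xc_y$. Then $t\in\Oc$ and
\[ t\equiv\ip{x',y'}\pmod{m\ell/2}. \]
In particular $t\equiv1\pmod{m_0}$. Both $\abs{t}$ and $|t^\dagger|$ are bounded by absolute constants, so $t=1$ because $m_0$ is large. The rest of the proof uses only that $t=1$.

The choice of $m$ forces $i=j$. Also $\ip{x-y,x-y}=(c_x-c_y)^2$. Since $x\neq y$, definiteness of the conjugate form gives $c_y=-c_x$. So $e$ is a unit vector and $\ip{x,e}=c_x$.

Modulo $\ell$, the vector $x'-y'$ is isotropic and is orthogonal to the unit vector $x'$. The ring $\Oc/\ell$ is a product of two fields, each preserved by complex conjugation. Over each field, the orthogonal complement of $x'$ in the plane is one-dimensional and nondegenerate. Hence $x'\equiv y'$ modulo $\ell$, and therefore modulo $m\ell$. As $1/(2c_x)$ is $K$ times a unit, it follows that $e\in\Zc$.
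\end{proof}

\begin{lemma}\label{lem:reflections} Every nontrivial element $\tau\in\ip{\Gamma,\rho}$ with a fixed point in $\Bb$ is the reflection in a line.
\end{lemma}

\begin{proof} The group $\Gamma$ is torsion free, so $\tau$ is an involution in $\rho\Gamma$. The projection $(1-\tau)/2$ is integral and has rank one. Its image $\Oc v$ is an orthogonal summand of $\Oc^3$, and $v\equiv ae_2\pmod4$ for some $a\in\Oc$ prime to $2$.

So $\ip{v,v}$ divides $\sqrt2$ and is prime to $2$. It is therefore a unit of $\Zb[\sqrt2]$. Its norm to $\Zb$ is congruent modulo $4$ to the absolute norm of $a$, which is an odd sum of two squares. So this norm is $+1$. Since $\ip{v,v}^\dagger>0$, we conclude that $\ip{v,v}>0$.
\end{proof}

An \emph{axis} is a line $e^\perp$ with $e\in\Zc$, or the fixed line of a reflection in $\ip{\Gamma,\rho}$.

\begin{lemma}\label{lem:collar} Fix $K$ and $R$. For all large $\ell$ the following hold.
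\begin{enumerate}
\item Distinct axes are at distance greater than $R$.
\item The lines $x^\perp$, $x\in\Lc$, which come within distance $R$ of an axis $Z$ form a configuration along $Z$, with spacing at least $D_0$.
\item Up to $G$, these configurations belong to a finite list which is independent of $R$ and $\ell$.
\item For $Z=e_2^\perp$, the vertices are the points $Z\cap u^\perp$, where $u\in u_i+m\Oc^2$ is a unit vector and $i\in\{1,2\}$. The slope at such a vertex is $c_i$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) The reflection in an axis belongs to $G$ and is congruent to $\rho$ modulo $\ell$. So the product of two of them lies in the congruence subgroup of level $\ell$. For large $\ell$, a nontrivial element of that subgroup moves every point by more than $2R$.

(2) First let $Z$ be the fixed line of $\tau\in\rho\Gamma$, and suppose that $x^\perp$ comes within $R$ of $Z$. Put $y=\tau x$. The number $t$ in the proof of Lemma~\ref{lem:pairs} is congruent to $1$ modulo $\ell$, and both $t$ and $t^\dagger$ are bounded. So $t=1$ for large $\ell$. Then $e=(x-y)/(2c_x)\in\Zc$ and $\tau e=-e$, so $Z=e^\perp$. Thus an axis which does not come from $\Zc$ has no nearby lines, and its configuration has no vertices.

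Now let $Z=e^\perp$ with $e\in\Zc$. For $x\in\Lc$ we have $\ip{x,e}-c_x\in\ell\Oc$. So if $x^\perp$ comes within $R$ of $Z$, then $\ip{x,e}=c_x$ for large $\ell$. In that case $u=x-c_xe$ is a unit vector in $\Oc^3$, orthogonal to $e$ and congruent to $e_1$ modulo $m_0$. The definitions show that $u-c_xe=x-2c_xe$ also lies in $\Lc$. The two lines $(u\pm\abs{c_x}e)^\perp$ pass through the vertex $Z\cap u^\perp$ and have the required form. By Lemma~\ref{lem:pairs} no other line passes through this vertex. The bound on the spacing follows from the choice of $m_0$.

(3) A unit vector $u\in\Oc^3$ orthogonal to $e\in\Zc$ automatically has last coordinate in $q\Oc$. So for given $e$, whether $u\pm c_ie$ lies in $\Lc_i^\pm$ depends only on the class of $u$ modulo $m$. Thus the configuration is determined by $e$ and by some residue classes modulo $m$. Its stabilizer in $G$ is cocompact on $Z$, and we take this stabilizer as $\Delta$. Since $G$ has finitely many conjugacy classes of reflections, there are finitely many possibilities.

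(4) This is the case $e=e_2$ of the description just given.
\end{proof}

\subsection{The finite cover} We use the following result.

\begin{theorem}[{Stover--Toledo~\cite[Theorem 1.2 and Section 2]{ST2022}}]\label{thm:ST} Let $\Gamma$ be a torsion free cocompact congruence lattice of simple type acting on $\Bb$. Let $D\subset\Gamma\backslash\Bb$ be a smooth totally geodesic divisor, and let $n\ge2$. Then the line bundle of $D$ has a holomorphic $n$-th root on some finite unramified cover of $\Gamma\backslash\Bb$.
\end{theorem}

By Lemmas~\ref{lem:pairs} and~\ref{lem:collar}, each of the three families $\Lc^+$, $\Lc^-$ and the axes consists of pairwise disjoint lines. Choose holomorphic functions $f_+$, $f_-=f_+\circ\rho$ and $f_0$ on $\Bb$ with these divisors. Let $\wh\Bb$ be the normalized cover
\[ y_+^4=f_+,\qquad y_-^4=f_-,\qquad y_2^3=f_0f_+f_-, \]
and let $\wh\Gamma$ be the group of all lifts of $\ip{\Gamma,\rho}$ to $\wh\Bb$.

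On a subgroup of finite index, Theorem~\ref{thm:ST} provides cocycles which are roots of the automorphy factors of $f_+$, $f_-$ and $f_0$. These cocycles lift that subgroup to $\wh\Bb$. So $\wh\Gamma$ has a normal subgroup $\wh\Gamma_1$ of finite index which maps injectively into $\Gamma$.

Let $\wh\rho$ be the lift of $\rho$ of order two which exchanges $y_+$ and $y_-$, and put $\Lambda=\langle\wh\Gamma_1,\wh\rho\rangle$. Then $\Lambda$ maps injectively onto a subgroup of finite index in $\ip{\Gamma,\rho}$.

Put $y_1=y_+/y_-$. Blow up all vertices in $\Bb$, and let $\wt\Bb$ be the normalized cover defined by $y_1$ and $y_2$. By Lemmas~\ref{lem:pairs} and~\ref{lem:collar}, every crossing of lines is a vertex of some configuration, so $\wt\Bb$ is smooth. The group $\Lambda$ acts on it properly and cocompactly. Define
\[ M=\Lambda\backslash\wt\Bb. \]

\begin{proposition}\label{prop:compact} Fix $K$ and $R$, and let $\ell$ be large. Then $M$ is a smooth compact surface. Over the $R$-neighborhood of each axis $Z$, it is the quotient of the corresponding part of a model of $Z$ by a subgroup of $\wt\Delta$ which acts freely and is cocompact over $Z$. For $Z=e_2^\perp$ the model is $\wt U/\wt\rho$.
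\end{proposition}

\begin{proof} Apply Lemma~\ref{lem:collar} with $2R$ in place of $R$. The $R$-neighborhood of $Z$ is convex, so units on it have roots. Hence $\wt\Bb$ and $\wt U$ are isomorphic over this neighborhood.

By Lemma~\ref{lem:reflections}, a nontrivial element of $\Lambda$ with a fixed point is an involution lying over the reflection in an axis $Z$. It acts by $y_+\mapsto gy_-$ and $y_-\mapsto g'y_+$, for some units $g,g'$. On $Z$ we have $gg'=1$, because its square is the identity, and $f_+=g^4f_-$. So over $Z$ it acts by $y_1\mapsto g^2/y_1$, and it fixes the two sheets $y_1=\pm g$.

On $\wt U$, the involutions over $\rho$ are $(y_1,y_2)\mapsto(i^j/y_1,-y_2)$. Those which fix a sheet over $Z$ have $j$ even, and these are conjugate to $\wt\rho$ by deck transformations. So we can choose the isomorphism to carry our involution to $\wt\rho$. The quotient by it is then the smooth surface $\wt U/\wt\rho$.

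If $\Lambda$ contains no element over the reflection in $Z$, the model is $\wt U$. In both cases, the rest of the stabilizer of $Z$ acts freely on the model, and cocompactly over $Z$. Finally, $\wh\rho\in\Lambda$ lies over the reflection in $e_2^\perp$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The vertex sets $\Pc_1$ and $\Pc_2$ in Lemma~\ref{lem:collar}(4) do not depend on $K$ or $\ell$. Each is nonempty and invariant under a cocompact group. Let $C_0$ be the constant of Proposition~\ref{prop:obstruction} for these sets, and fix $K>3C_0+3$.

Fix an admissible pair $(r,\delta)$. Apply Proposition~\ref{prop:metric} to both models of each configuration in the finite list of Lemma~\ref{lem:collar}(3). Choose one number $R$ which works for all of them. Enlarge it so that, outside the $R$-neighborhood of the axis, the two lines through a vertex are at distance greater than $1$. Now choose $\ell$ so that Lemma~\ref{lem:collar} and Proposition~\ref{prop:compact} hold with $2R+10$ in place of $R$, and let $M$ be the resulting surface.

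Over the $(R+2)$-neighborhoods of the axes, give $M$ the metrics of Proposition~\ref{prop:metric}. Outside the $R$-neighborhoods use
\[ \omega_\Bb+\sum_{x\in\Lc}\ddb\beta_{r,\delta}(s_{x^\perp}). \]
By Lemma~\ref{lem:pairs}, the terms of the sum have disjoint supports there. So this metric is locally $\omega_\Bb$ or $\omega_{r,\delta}$, and it is negative. The definitions agree where they overlap. Hence $M$ is a compact K\"ahler surface with negative sectional curvature.

Let $X$ be the universal cover of $M$, and let $F:X\to\Cb^2$ be a bounded holomorphic map. By the Cauchy estimates, $dF_1\wedge dF_2$ is bounded in the metric lifted from $M$. Since $c_1/c_2\ge K/3>C_0$, Propositions~\ref{prop:compact} and~\ref{prop:obstruction} show that this form has a zero. So $F$ has a critical point.

If a bounded domain covered $M$, then $X$ would cover that domain, and the covering map would be bounded and have no critical points. This proves Theorem~\ref{thm:main}. \qed

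\begin{proof}[Proof of Corollary~\ref{cor:main}] The product of $M$ with $d-2$ curves of genus two has the stated curvature. Suppose a bounded domain covered it. Then its universal cover would carry a bounded nowhere vanishing holomorphic $d$-form. Restrict this form to $X\times\{\mathrm{point}\}$, and contract it with fixed tangent vectors to the other factors. The result is a bounded nowhere vanishing holomorphic two-form on $X$, contrary to Proposition~\ref{prop:obstruction}.
\end{proof}

\begin{thebibliography}{Wu67}

\bibitem[BH99]{BH1999} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[Cal79]{C1979} E.~Calabi, M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 269--294.

\bibitem[Der05]{D2005} M.~Deraux, A negatively curved K\"ahler threefold not covered by the ball, \emph{Invent. Math.} 160 (2005), 501--525.

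\bibitem[GW79]{GW1979} R.~E. Greene and H.~Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 47--84.

\bibitem[GH25]{GH2025} H.~Guenancia and U.~Hamenst\"adt, K\"ahler--Einstein metrics of negative curvature, arXiv:2503.02838.

\bibitem[Hir83]{H1983} F.~Hirzebruch, Arrangements of lines and algebraic surfaces, in \emph{Arithmetic and geometry II}, Progr. Math. 36, Birkh\"auser, 1983, 113--140.

\bibitem[MS80]{MS1980} G.~D. Mostow and Y.-T. Siu, A compact K\"ahler surface of negative curvature not covered by the ball, \emph{Ann. of Math.} 112 (1980), 321--360.

\bibitem[Ope26]{O2026} OpenAI, A negatively pinched K\"ahler threefold without bounded holomorphic coordinates, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ros79]{R1979} J.-P. Rosay, Sur une caract\'erisation de la boule parmi les domaines de $\Cb^n$ par son groupe d'automorphismes, \emph{Ann. Inst. Fourier} 29 (1979), 91--97.

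\bibitem[Ses06]{S2006} H.~Seshadri, Negative sectional curvature and the product complex structure, arXiv:math/0602289.

\bibitem[ST22]{ST2022} M.~Stover and D.~Toledo, Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties, arXiv:2108.12404.

\bibitem[Tre15]{T2015} R.~Treger, On a conjecture of H.~Wu, arXiv:1503.00938.

\bibitem[Won77]{W1977} B.~Wong, Characterization of the unit ball in $\Cb^n$ by its automorphism group, \emph{Invent. Math.} 41 (1977), 253--257.

\bibitem[Wu67]{W1967} H.~Wu, Normal families of holomorphic mappings, \emph{Acta Math.} 119 (1967), 193--233.

\bibitem[Zhe96]{Zh1996} F.~Zheng, Examples of non-positively curved K\"ahler manifolds, \emph{Comm. Anal. Geom.} 4 (1996), 129--160.

\bibitem[Zim19]{Z2019} A.~Zimmer, Smoothly bounded domains covering compact manifolds, arXiv:1910.05288.

\end{thebibliography}

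\end{document}
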